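\documentclass{scrartcl}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PU}{\mathrm{PU}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
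\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\title{Golden gates for any number of qubits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct golden gate sets in $\PU(n)$ for every $n$ divisible by $4$, and hence for any number of qubits greater than one. Their words cover almost all of the group at the optimal rate up to a logarithmic power, shortest words are computable in polynomial time, and so are approximations whose length is within a constant factor of the optimum. For $n\equiv 2\pmod 4$ the same holds with an oracle for factoring in the approximation step. Earlier constructions need groups of class number one, which exist only for $n\le 8$.
\end{abstract}

\section{Introduction}
A basic problem in quantum computation is to approximate an arbitrary element of $\PU(n)$ by a short word in a fixed finite set $S$ of gates; for $m$ qubits one has $n=2^m$. Balls around $N$ points can cover most of the group only if each has volume at least about $1/N$. One would like the words of a given length to attain this bound, and one would also like to be able to find them. Sets with both properties are called golden gates. The notion is due to Sarnak (cf. \cite{Sar,PS}), and the first examples, in $\PU(2)$, combine the Hecke operators of Lubotzky, Phillips and Sarnak (\cite{LPS}) with an algorithm of Ross and Selinger (\cite{RS}).

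Evra and Parzanchevski extended the definition to all $n$ and treated $\PU(3)$ (cf. \cite{EP}). Dalal, Evra and Parzanchevski obtained gates for two and three qubits (cf. \cite{DEP} and the companion paper described there), and Dalal, M\'inguez and Zou gave an example in $\PU(5)$, conditional on the endoscopic classification (cf. \cite{DMZ}). All of these come from definite unitary groups of class number one. The arithmetic group then acts transitively on an orbit of vertices of a building, so that word length is a distance in the building and the sum over a sphere of words is a Hecke operator. By a theorem of Mohammadi and Salehi Golsefidy (\cite{MSG}) there are no such groups for $n>8$, and it was already observed in \cite{PS} that the optimal features are lost when one drops the class number condition or inverts more than one prime. The existence of golden gates on four or more qubits has thus remained open.

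In this article we show that golden gates exist whenever $4$ divides $n$, and for the other even $n$ if the approximation algorithm may call a factoring oracle (Theorem \ref{main}). The proofs use no heuristic assumptions. They also avoid the endoscopic classification; the automorphic input is Labesse's weak base change and Caraiani's temperedness theorem.

We use a form of $\SU(n)$ that has rank one at two primes, so that its arithmetic subgroup $\Gamma$ acts on a product of two trees. An orbit of $\Gamma$ contains only a small fraction of the vertices. In a single tree a path through the orbit would have to make detours, and these would cost an exponential factor in the covering rate. In a product of trees, however, two vertices span a rectangle in which every monotone path is an $\ell^1$-geodesic. A percolation argument shows that with positive probability one of these geodesics meets the orbit at every multiple of a fixed distance $R$, and then nothing is lost. The shape of the generating set is chosen so that, for every element of $\Gamma$, some shortest word stays close to this rectangle, where it can be found by a direct search. Finally, we do not need the Ramanujan property. We show that the non-tempered spectrum at the two primes is contained in a finite set, and this is enough for equidistribution in $L^1$ at the optimal scale.

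Section \ref{groupsection} contains the definitions, the main theorem and the construction of the gates. In section \ref{heckesection} we determine the relevant spectrum and derive two mixing estimates. Section \ref{percsection} contains the percolation argument and the covering theorem, and section \ref{algosection} describes the algorithms.

\section{Golden gates and unitary groups}\label{groupsection}
Throughout, $n$ is fixed, and implied constants and algorithms may depend on it. Compact groups carry their Haar probability measure $\vol$. We give $\PU(n)$ the bi-invariant metric induced by the operator norm on $\SU(n)$.

\subsection{Golden gates}
For a finite symmetric set $S\subset\PU(n)$ let $|\gamma|$ be the word length of $\gamma\in\langle S\rangle$, and let $S^{(\ell)}$ be the set of elements of length exactly $\ell$.

\begin{Definition}\label{golden}
The set $S$ is a golden gate set if it has the following properties.
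\begin{enumerate}
\item (Covering) There is $c>0$ such that the balls of volume $(\log|S^{(\ell)}|)^c/|S^{(\ell)}|$ around the points of $S^{(\ell)}$ cover a set whose volume tends to $1$ as $\ell\to\infty$.
\item (Growth) The number $|S^{(\ell)}|$ grows exponentially.
\item (Navigation) A shortest word for an element of $\langle S\rangle$, given as a matrix, can be computed in polynomial time.
\item (Approximation) There are $N\ge1$ and a randomized algorithm which, given $g\in\PU(n)$, $0<\varepsilon<1$ and $\ell\ge1$ such that some word of length at most $\ell$ is within $\varepsilon$ of $g$, finds a word of length at most $N\ell$ within $\varepsilon$ of $g$. Its expected running time is polynomial in $\ell$ and $\log(1/\varepsilon)$.
\end{enumerate}
\end{Definition}

Here $g$ is available to any requested precision. The first three conditions are those of \cite[\S2.2]{EP}. There the fourth is phrased differently: $g$ is to be a product of boundedly many elements whose optimal approximations can be found. We use instead the requirement of optimality up to a constant factor, as in the first arXiv version of \cite{DEP}.

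\begin{Theorem}\label{main}
Let $n$ be even. There is a finite symmetric set $S\subset\PU(n)$ that satisfies conditions 1--3, with $c=6$. If $4\mid n$ it also satisfies condition 4, so it is a golden gate set. If $n\equiv2\pmod4$ it satisfies condition 4 with an oracle for factoring integers.
\end{Theorem}

The theorem is the combination of Theorems \ref{covering}, \ref{navigation} and \ref{approximation} below.

\subsection{The arithmetic group}
Write $n=2d$ and put
\begin{equation}
 F=\Q(\sqrt3),\qquad E=F(i)=\Q(\zeta_{12}),\qquad p=13,\qquad q=p^d.
\end{equation}
The extension $E/F$ is unramified at all finite places, and $p$ splits completely in $E$. Let $\fp_1,\fp_2$ be the primes of $F$ above $p$ and write $\fp_j\CO_E=\fP_j\overline{\fP}_j$. Let $D$ be the central division algebra of degree $d$ over $E$ with invariant $1/d$ at $\fP_1$ and $\fP_2$, invariant $-1/d$ at their conjugates, and no other ramification.

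\begin{Lemma}\label{algebra}
The algebra $D$ has a positive involution $\tau$ of the second kind over $F$. If $d$ is even, $\tau$ can be chosen so that $D$ contains a totally definite quaternion algebra $Q$ over a totally real field $F'$ on which $\tau$ is the canonical involution.
\end{Lemma}
\begin{proof}
The corestriction of $D$ to $F$ is trivial, so an involution of the second kind exists (\cite[Thm. 3.1]{KMRT}). By weak approximation it becomes positive after conjugation by a suitable symmetric element.

Let $d$ be even. Choose a totally real extension $F'/F$ of degree $d/2$ with only one prime above each $\fp_j$. Let $Q/F'$ be ramified at these two primes and at the $d$ real places. The local degrees show that $F'E$ embeds into $D$. Its centralizer is a quaternion algebra over $F'E$ ramified exactly at the four primes above $p$, hence is isomorphic to $Q\otimes_{F'}F'E$. The tensor product of the canonical involution with complex conjugation extends to an involution $\tau$ of $D$ (\cite[Thm. 4.14]{KMRT}).

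At a real place of $F$ this involution is adjoint to a Hermitian form on $\C^d$. The idempotents of $F'\otimes_F\R$ split the form into orthogonal planes, each of which is definite because $Q$ is. Conjugating $\tau$ by an element of $F'$ with suitable signs makes it positive and does not change it on $Q$.
\end{proof}

Let $\widetilde G$ be the unitary group over $F$ of the form $x_1^\tau x_1+x_2^\tau x_2$ on $D^2$, and let $G$ be the kernel of the reduced norm in $\widetilde G$. At both real places $G$ is $\SU(n)$. We fix one of them, identify $\tau$ there with the conjugate transpose on $\C^{d\times d}$, and write $U=\SU(n)$ for the corresponding group. At every inert prime the form is hyperbolic, since $-1$ is a local norm, so $\widetilde G$ is quasi-split there.

The group $G_j=G(F_{\fp_j})=\SL_2(D_{\fP_j})$ acts on a $(q+1)$-regular tree $T_j$. Let $o_j$ be the standard vertex and $K_j$ its stabilizer. We call the vertices in $G_jo_j$ even, and we put $o=(o_1,o_2)$ and $K=K_1\times K_2$. Fix an $\CO_E$-order $\CO_D$ in $D$ and set
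\begin{equation}
 \Gamma=G(F)\cap\CO_D[1/p]^{2\times2},\qquad h_j(\gamma)=\dist(o_j,\gamma o_j).
\end{equation}
Then $\Gamma$ is a cocompact lattice in $G_1\times G_2$, and the stabilizer $\Gamma_o$ of $o$ is finite. By strong approximation $\Gamma$ is dense in $U\times G_1$ and in $U\times G_2$.

\subsection{The gates}
\begin{Lemma}\label{slack}
There is an integer $s\ge1$ with the following property. Every pair of even vertices can be moved into $\Gamma o$ by moving either one of its coordinates a distance at most $s$ and keeping the other fixed.
\end{Lemma}
\begin{proof}
The group $\Gamma$ is transitive on the even vertices of $T_1$, and the stabilizer of $o_1$ is cocompact on $T_2$. The same holds with the two trees interchanged.
\end{proof}

\begin{Definition}
For an integer $M\ge s$ put $R=16M$ and
\begin{equation}\label{gates}
 S=\{\gamma\in\Gamma~:~\max(h_1(\gamma),2s)+\max(h_2(\gamma),2s)\le R\}.
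\end{equation}
\end{Definition}

The integer $M$ will be fixed in Lemma \ref{sparse}. The set $S$ is finite and symmetric, and it is stable under multiplication by $\Gamma_o$, which contains the kernel of $\Gamma\to\PU(n)$. Passing to $\PU(n)$ therefore does not change the length of a non-central element, and we use the same letter for the image of $S$. We call a pair $(\gamma o,\gamma'o)$ a step if $\gamma^{-1}\gamma'\in S$; this is a condition on the two distances between the points. For $\ell\ge1$ we have $|\gamma|\le\ell$ if and only if $o$ can be joined to $\gamma o$ by $\ell$ steps.

\begin{Lemma}\label{length}
The set $S$ generates $\Gamma$, and
\begin{equation}
 (h_1(\gamma)+h_2(\gamma))/R\le|\gamma|\le 1+h_1(\gamma)+h_2(\gamma).
\end{equation}
In particular $|S^{(\ell)}|\ll\ell q^{R\ell}$.
\end{Lemma}
\begin{proof}
The lower bound is the triangle inequality, and the last assertion follows by counting vertices. For the upper bound join $o$ to $\gamma o$ by moves of length $2$ in one tree at a time, and push the intermediate points into $\Gamma o$ along $T_2$. Consecutive points then have distances at most $2$ and $2s+2$, and $4s+2\le R$.
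\end{proof}

\section{Hecke operators}\label{heckesection}
We work on the probability space
\begin{equation}
 Y=\Gamma\backslash(U\times G_1\times G_2),
\end{equation}
with the action $(gf)(y)=f(yg)$ on functions. By strong approximation $L^2(Y)$ is a subspace of $L^2(G(F)\backslash G(\A_F))$, and its only $G_j$-invariant vectors are the constants. Let $L^2_0(Y)$ be their orthogonal complement. For a compact subgroup $H$ we write $e_H$ for averaging over $H$.

Let $\varpi$ be a uniformizer of $D_{\fP_j}$ and $a_j=\diag(\varpi,\varpi^{-1})\in G_j$. This element translates a line through $o_j$ by $2$. Let $I_j$ be the Iwahori subgroup that fixes the first edge from $o_j$ towards $a_jo_j$. The operators
\begin{equation}
 \Theta_j=e_{I_j}a_je_{I_j},\qquad j=1,2,
\end{equation}
commute, and they are contractions on $L^1(Y)$ and on $L^2(Y)$.

\subsection{The non-tempered spectrum}
We use the following known result.

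\begin{Theorem}[\protect{\cite[Cor. 5.3]{Lab}, \cite{MW1}, \cite[Thm. 1.2]{Car}}]\label{basechange}
Let $\widetilde\pi$ be an automorphic representation of $\widetilde G(\A_F)$. There are unitary cuspidal representations $\Pi_i$ of groups $\GL_{n_i}(\A_E)$, tempered at all finite places, and numbers $m_i\in\frac12\Z$, such that $\boxplus_i\,\Pi_i|\det|^{m_i}$ is the base change of $\widetilde\pi$ at almost all places.
\end{Theorem}

Labesse's theorem applies because $[F:\Q]\ge2$ and $\widetilde G$ is compact at infinity. It gives a cohomological isobaric sum of conjugate self-dual discrete representations. By M{\oe}glin and Waldspurger these are sums of half-integral twists of conjugate self-dual cuspidal representations. The latter are regular algebraic up to a unitary twist, so Caraiani's theorem applies to them.

Theorem \ref{basechange} says nothing about the components at $\fp_1$ and $\fp_2$. We recover what we need from the global functional equation of Plancherel measures, a method used for instance in \cite{MS}.

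\begin{Lemma}\label{halfintegral}
Let $\widetilde\pi$ occur in $L^2(\widetilde G(F)\backslash\widetilde G(\A_F))$. Suppose that the cuspidal support of $\widetilde\pi_{\fp_j}$ consists of two characters $\chi_1,\chi_2$ of $D_{\fP_j}^\times$ with $|\chi_1|=|\chi_2|^{-1}=|\Nrd|^\sigma$ and $0<\sigma<d/2$. Then $\sigma\in\frac12\Z$.
\end{Lemma}
\begin{proof}
Add a hyperbolic plane over $D$ to our Hermitian form. The resulting unitary group has a maximal parabolic subgroup with Levi factor $D^\times\times\widetilde G$, which is anisotropic modulo its center. Choose a unitary Hecke character $\omega$ of $E$ such that $\omega\circ\Nrd$ agrees with $\chi_1$ on the units at $\fP_j$. Consider the cuspidal representations
\[
 \rho_w=(\omega|\cdot|_E^w)\circ\Nrd\ \otimes\ \widetilde\pi,\qquad w\in\C.
\]
At a place $v$, the standard intertwining operators to the opposite parabolic subgroup and back compose to a scalar $\mu_v(w)^{-1}$. The global composition is the identity (\cite[IV.1.10]{MW2}). Let $\Sigma$ be a sufficiently large finite set of places. The Gindikin--Karpelevich formula gives, up to a non-zero constant,
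\begin{equation}\label{plancherel}
 \prod_{v\in\Sigma}\mu_v(w)=\prod_{k=1}^2
 \frac{L^\Sigma(kw,\rho_0,r_k)}{L^\Sigma(1-kw,\rho_0,r_k^\vee)}\cdot
 \frac{L^\Sigma(-kw,\rho_0,r_k^\vee)}{L^\Sigma(1+kw,\rho_0,r_k)},
\end{equation}
where $r_1$ is the tensor product representation and $r_2$ is an Asai representation.

By Theorem \ref{basechange} the $L$-function of $r_1$ is a product of half-integral shifts of standard $L$-functions of cuspidal representations that are tempered at all finite places. That of $r_2$ is a product of integral shifts of $L$-functions of unitary Hecke characters. Their functional equations turn the right side of \eqref{plancherel} into an exponential times a quotient of local factors at $\Sigma$. The archimedean factors have their poles in a horizontal strip. Hence every zero of \eqref{plancherel} with sufficiently large imaginary part has real part in $\frac12\Z$.

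Now consider $v=\fp_1,\fp_2$, where the group is $\GL_4$ over a division algebra. By the product formula, $\mu_v$ is a product of rank one factors attached to pairs in the cuspidal support of $\rho_{w,v}$ that lie in different blocks of the Levi factor. Such a factor has neither zeros nor poles unless the two members are unramified twists of each other (cf. \cite[IV, V.2]{Wal}). In that case they are characters $\chi,\chi'$, and the factor is a constant multiple of
\[
 \frac{(1-X)(1-X^{-1})}{(1-q^{-1}X)(1-q^{-1}X^{-1})},\qquad X=(\chi/\chi')(\varpi).
\]
The two outer blocks carry characters of exponents $\re w$ and $-\re w$. Since $\widetilde\pi_v$ is unitary, any character in its cuspidal support has exponent in $[-d/2,d/2]$. As $|\Nrd\varpi|=p^{-1}$ and $q=p^d$, it follows that $\mu_{\fp_1}\mu_{\fp_2}$ has no pole in $|\re w|<d/2$. The factor that pairs the first block with $\chi_1$ vanishes on a progression $w_0+(2\pi i/\log p)\Z$ with $\re w_0=\sigma$.

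For the other finite $v\in\Sigma$, with residue cardinality $q_v$, the function $\mu_v$ is rational in $q_v^{-w}$. Since $\log q_v/\log p$ is irrational, it has only finitely many poles on this progression. The same is true at the archimedean places, where $\mu_v$ is a quotient of products of gamma functions. Thus \eqref{plancherel} vanishes at almost all points of the progression, and $\sigma\in\frac12\Z$.
\end{proof}

\begin{Proposition}\label{spectrum}
Let $\pi$ be an irreducible $G_j$-subrepresentation of $L^2_0(Y)$. Then $\pi^{I_j}$ has dimension at most $2$, and one of the following holds on this space.
\begin{enumerate}
\item All eigenvalues of $\Theta_j$ have absolute value at most $q^{-1}$.
\item $\Theta_j$ is diagonalizable with eigenvalues in the finite set $\Lambda=\{q^{-1}p^{\pm k}:1\le k<d\}$.
\end{enumerate}
\end{Proposition}
\begin{proof}
If $\pi^{I_j}\ne0$, then $\pi$ embeds into an unramified principal series. The Iwahori-fixed space of the latter has dimension $2$, and $\Theta_j$ acts on it with eigenvalues $q^{-1}z^{\pm1}$, where $z^{\pm1}$ are the values of the inducing character at $a_j^{\pm1}$ (cf. \cite{Cas}). We may assume $|z|\ge1$. Let $K_j'$ be the stabilizer of the second vertex fixed by $I_j$. If $\pi$ has no vector fixed by $K_j$ or $K_j'$, it is the Steinberg representation and the eigenvalue is $q^{-2}$.

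Otherwise, say $\pi^{K_j}\ne0$. Summation over neighbours gives intertwining operators between the levels $K_j$ and $K_j'$. They are adjoint to each other, and their product is $q+1$ plus the sum over the sphere of radius $2$; this is the rank one case of \cite[\S4]{Sch}. The product acts on $\pi^{K_j}$ by $q(2+z+z^{-1})$, so
\[
 0\le q(2+z+z^{-1})\le(q+1)^2.
\]
Equality on the right would give a vector fixed by both $K_j$ and $K_j'$, hence by $G_j$. Thus $|z|=1$ or $1<z<q$.

In the second case $\pi$ is a local component of an automorphic representation of $G$. Restrictions of automorphic forms on the compact space $\widetilde G(F)\backslash\widetilde G(\A_F)$ are dense in $L^2(G(F)\backslash G(\A_F))$. Hence $\pi$ occurs in the restriction of some $\widetilde\pi_{\fp_j}$. The cuspidal support of $\widetilde\pi_{\fp_j}$ is as in Lemma \ref{halfintegral}, with $z=p^{2\sigma}$. So $z$ is a power of $p$.
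\end{proof}

\subsection{Mixing}
A contraction of a space of dimension at most $2$ whose eigenvalues have absolute value at most $\lambda\le1$ has $r$-th power of norm at most $(r+1)\lambda^{r-1}$. This follows from its triangular form in an orthonormal basis (cf. \cite{LP}). All eigenvalues in Proposition \ref{spectrum} have absolute value at most $1/13$, so
\begin{equation}\label{gap}
 \|\Theta_j^r\|_{L^2_0(Y)}\le 2^{2-r}\qquad(r\ge1).
\end{equation}
The next lemma shows that the eigenvalues in $\Lambda$ do no harm in $L^1$. Put $\Theta=\Theta_1\Theta_2$.

\begin{Lemma}\label{L1}
For $g\in L^2(Y)$ and integers $0\le k<r$ we have
\begin{equation}
 \Big\|\Theta^rg-\int g\Big\|_1\ll2^{-k}\|g\|_1+r^2q^{-2(r-k)}\|g\|_2.
\end{equation}
\end{Lemma}
\begin{proof}
We may assume $\int g=0$. Let $P$ be the polynomial of degree less than $|\Lambda|$ with $P(\lambda)=\lambda^k$ for $\lambda\in\Lambda$, and $P=0$ if $\Lambda$ is empty. Its coefficients are $O(2^{-k})$. Put
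\[
 W_j=\Theta_j^r-\Theta_j^{r-k}P(\Theta_j).
\]
As an operator on $L^1(Y)$, the difference $\Theta^r-W_1W_2$ has norm $O(2^{-k})$. The operator $W_j$ vanishes on the representations of the second type in Proposition \ref{spectrum} and has norm $O(rq^{-(r-k)})$ on those of the first type. Hence $\|W_1W_2g\|_1\le\|W_1W_2g\|_2\ll r^2q^{-2(r-k)}\|g\|_2$.
\end{proof}

The operators $\Theta_j$ compute correlations along the axis of $a_j$.

\begin{Lemma}\label{markov}
Let $f,g\in L^2(Y)$. Suppose that $f$ is invariant under the subgroup of $G_j$ fixing all $a_j^to_j$ with $t\le0$, and $g$ under the subgroup fixing all $a_j^to_j$ with $t\ge0$. Then $\langle f,a_j^rg\rangle=\langle f,\Theta_j^rg\rangle$ for $r\ge1$.
\end{Lemma}
\begin{proof}
We drop the index $j$. Let $H^-$ and $H^+$ be the subgroups of $I$ that fix the negative and the positive half of the axis. The Iwahori decomposition gives $I=H^-H^+$, so $e_I=e_{H^-}e_{H^+}$. Thus $\langle f',g'\rangle=\langle f',e_Ig'\rangle$ whenever $f'$ is $H^-$-invariant and $g'$ is $H^+$-invariant. The first property is preserved by $a^{-1}$, and the second by $a$ and by $e_I$. We can therefore insert $e_I$ on both sides of each factor $a$ in $\langle f,a^rg\rangle$, working from right to left.
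\end{proof}

\section{Percolation and covering}\label{percsection}
Let $O\subset Y$ be the image of $U\times K$ and let $\delta=\PP(O)>0$. For a site $u=(u_1,u_2)\in\Z^2$ put $a^u=a_1^{u_1}a_2^{u_2}$. We call $u$ open for $y\in Y$ if $ya^u\in O$. For $y=\Gamma(x,g)$, with $x\in U$ and $g\in G_1\times G_2$, this means that $ga^uo\in\Gamma o$. The open sites form a stationary random subset of $\Z^2$.

Suppose that two events $A,A'$ are determined by two finite sets of sites, and that in one of the coordinates every site of the second set exceeds every site of the first by at least $r\ge1$. Then Lemma \ref{markov} and \eqref{gap} give
\begin{equation}\label{decoupling}
 |\PP(A\cap A')-\PP(A)\PP(A')|\le2^{2-r}.
\end{equation}

\subsection{Geodesics through open sites}
For $(t,z)\in\Z^2$ define the cell
\begin{equation}
 \{(4Mt+u,\,4Mt-u)~:~Mz\le u<M(z+1)\},
\end{equation}
which we identify with the point $(t,z)$. Distances in the $(t,z)$-plane are taken in the maximum norm. Let $Z_0$ be the set of cells without an open site.

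We sort $Z_0$ into isolated clusters of increasing size. This is the method of islands, which goes back to G\'acs (cf. \cite{DRS}). Put
\[
 \alpha_0=100,\qquad\beta_k=100\cdot2^k\alpha_k,\qquad\alpha_{k+1}=100\beta_k,
\]
\[
 Z_{k+1}=\{c\in Z_k~:~\alpha_k<\|c-c'\|\le\beta_k\text{ for some }c'\in Z_k\}.
\]
Let $\CG_m$ be the event that, for every $k\le m$, no point of $Z_k$ is within $\beta_k$ of the origin. It is determined by finitely many sites. Put $\CG=\bigcap_m\CG_m$.

\begin{Lemma}\label{sparse}
If $M$ is sufficiently large, then $\PP(O\cap\CG)\ge\delta/2$.
\end{Lemma}
\begin{proof}
Let $p_k=\PP(c\in Z_k)$, which does not depend on $c$. By \eqref{decoupling} the number of open sites in a cell has mean $\delta M$ and variance $O(M)$, so $p_0=O(1/M)$.

The event $c\in Z_k$ is determined by the cells within $\beta_0+\dots+\beta_{k-1}\le\alpha_k/50$ of $c=(t,z)$. The two coordinates of their sites are within $M(\alpha_k/10+1)$ of $M(4t+z)$ and $M(4t-z)$. If $\|c-c'\|>\alpha_k$, then one of the forms $4t\pm z$ differs by more than $\alpha_k$ at $c$ and $c'$. So \eqref{decoupling} applies with $r=M\alpha_k/2$ and yields
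\[
 p_{k+1}\le(2\beta_k+1)^2\big(p_k^2+2^{2-M\alpha_k/2}\big).
\]

Put $C_k=2(2\beta_k+1)^2$. Since $\log C_k=O(k^2+1)$, the product $C=\prod_kC_k^{2^{-k-1}}$ converges. Given $0<\eta<1$, define $\eta_0=\eta$ and $\eta_{k+1}=C_k\eta_k^2$, so that $\eta^{2^k}\le\eta_k\le(C\eta)^{2^k}$. If $M$ is so large that $p_0\le\eta$ and $2^{-M}\le\eta$, then $2^{2-M\alpha_k/2}\le\eta_k^2$, and by induction $p_k\le\eta_k$ for all $k$. Hence
\[
 1-\PP(\CG)\le\sum_k C_k(C\eta)^{2^k},
\]
which is less than $\delta/2$ for small $\eta$.
\end{proof}

We fix such an $M\ge s$ from now on.

\begin{Lemma}\label{path}
Let $r=4M\ell$ and suppose that $y$ and $ya^{(r,r)}$ both lie in $O\cap\CG$. Then there are open sites $(0,0)=u^0,u^1,\dots,u^\ell=(r,r)$ such that the two coordinates of each difference $u^{t+1}-u^t$ are greater than $2M$ and have sum $8M$.
\end{Lemma}
\begin{proof}
By assumption no point of $Z_k$ is within $\beta_k$ of $(0,0)$ or of $(\ell,0)$. By descending induction we construct functions $f_k:[0,\ell]\to\R$ that vanish at both ends, are $2^{-k}$-Lipschitz, and have graph at distance more than $\alpha_k$ from every point of $Z_k$. If $\beta_k\ge\ell+\alpha_k$ we take $f_k=0$.

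Suppose that $f_{k+1}$ is given. Among the points of $Z_k$ within $\alpha_k$ of its graph choose a maximal set $\mathcal C$ with mutual distances greater than $\alpha_k$. A point $c\in\mathcal C$ is not in $Z_{k+1}$, so
\begin{equation}\label{isolated}
 c'\in Z_k,\ \|c'-c\|\le\beta_k\quad\Longrightarrow\quad\|c'-c\|\le\alpha_k.
\end{equation}
Choose $t_c$ with $\|c-(t_c,f_{k+1}(t_c))\|\le\alpha_k$. The numbers $t_c$ are more than $\beta_k-2\alpha_k$ apart from each other and from $0$ and $\ell$. Define $f_k$ by adding to $f_{k+1}$, for each $c$, a tent function of height $10\alpha_k$ supported on $|t-t_c|\le\beta_k/4$. The supports are disjoint and the slopes are at most $2^{-k-1}$, so the first two properties hold.

Assume that some $c'\in Z_k$ is within $\alpha_k$ of a point $(t,f_k(t))$. If $t$ lies in the support of the tent at $c$, then $\|c'-c\|\le12\alpha_k+\beta_k/4\le\beta_k$, and \eqref{isolated} gives $\|c'-c\|\le\alpha_k$. If $t$ lies in no support, then $f_k(t)=f_{k+1}(t)$, and by maximality $\|c'-c\|\le\alpha_k$ for some $c\in\mathcal C$. In both cases $(t,f_k(t))$ is within $3\alpha_k$ of $(t_c,f_{k+1}(t_c))$. This contradicts
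\[
 f_k(t)\ge f_k(t_c)-3\alpha_k=f_{k+1}(t_c)+7\alpha_k,
\]
and the induction is complete.

For integers $0\le t\le\ell$ the cell $(t,\lfloor f_0(t)\rfloor)$ is not in $Z_0$. Choose an open site $u^t$ in it, taking $(0,0)$ and $(r,r)$ at the ends. Consecutive values of $\lfloor f_0(t)\rfloor$ differ by at most $1$, so $u^{t+1}-u^t=(4M+u,4M-u)$ with $|u|<2M$.
\end{proof}

\subsection{The covering theorem}
\begin{Theorem}\label{covering}
Let $B$ be the ball around $1\in\PU(n)$ of volume $\ell^{9/2}q^{-R\ell}$. Then $\vol(S^{(\ell)}B)\to1$ as $\ell\to\infty$. Consequently $S$ satisfies conditions 1 and 2 of Definition \ref{golden}, with $c=6$.
\end{Theorem}
\begin{proof}
Let $X$ be the complement of $S^{(\ell)}B$. We regard $X$ and $B$ as subsets of $U$ by taking preimages. For $A\subset U$ let $[A]\subset O$ be the image of $A\times K$. The average of $\ind_{[A]}$ under right translation by $U$ is $\vol(\Gamma_oA)\ind_O$, while the events $\CG_m$ and $\CG$ are $U$-invariant. Put $r=4M\ell$ and $a=a_1a_2$.

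We claim that there is no $y\in[X]\cap\CG$ with $ya^r\in[B]\cap\CG$. Otherwise write $y=\Gamma(x,\kappa)$ with $x\in X$ and $\kappa\in K$. There is $\gamma\in\Gamma$ with $x\in\gamma B$ and $\gamma o=\kappa a^ro$. For the sites of Lemma \ref{path} the points $\kappa a^{u^t}o$ lie in $\Gamma o$ and join $o$ to $\gamma o$. The two distances between consecutive points exceed $4M\ge2s$ and add up to $R$, so these are steps and $|\gamma|\le\ell$. On the other hand $h_1(\gamma)+h_2(\gamma)=4r=R\ell$. Hence $|\gamma|=\ell$, which contradicts $x\in X$.

Now fix $m$ and put
\[
 f=\ind_{[X]\cap\CG_m},\qquad g=\vol(B)^{-1}\ind_{[B]\cap\CG_m}.
\]
By the claim, $f(y)g(ya^r)$ vanishes unless $y$ or $ya^r$ lies in $\CG_m\setminus\CG$. Averaging over $U$ therefore gives
\begin{equation}\label{upper}
 \langle f,a^rg\rangle\le2|\Gamma_o|\,\PP(\CG_m\setminus\CG).
\end{equation}
In the same way Lemma \ref{sparse} gives $\int f\ge\vol(X)\delta/2$ and $\int g\ge\delta/2$. Moreover $\|g\|_1\ll1$ and $\|g\|_2\ll\vol(B)^{-1/2}=\ell^{-9/4}q^{2r}$.

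Choose $b$ such that $\CG_m$ is determined by the sites in $[-b,b]^2$. Since $[X]$ and $[B]$ are $K$-invariant, Lemma \ref{markov} applies to $a^{-b}f$ and $a^bg$ at both primes. For $r>2b$ it gives
\[
 \langle f,a^rg\rangle=\langle a^{-b}f,\Theta^{r-2b}a^bg\rangle.
\]
As $0\le f\le1$, Lemma \ref{L1} shows that for fixed $k$ and large $\ell$
\[
 \langle f,a^rg\rangle=\int f\int g+O\big(2^{-k}+q^{2k+4b}\ell^{-1/4}\big).
\]
We compare this with \eqref{upper} and let first $\ell$ and then $k$ tend to infinity. This yields
\[
 \frac{\delta^2}{4}\limsup_{\ell\to\infty}\vol(X)\le2|\Gamma_o|\,\PP(\CG_m\setminus\CG).
\]
The right side tends to $0$ as $m\to\infty$, which proves the first assertion.

It follows that $|S^{(\ell)}|\gg\ell^{-9/2}q^{R\ell}$. Together with Lemma \ref{length} this gives exponential growth and $(\log|S^{(\ell)}|)^6/|S^{(\ell)}|\gg\ell^5q^{-R\ell}$, which exceeds $\vol(B)$ for large $\ell$.
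\end{proof}

\section{Algorithms}\label{algosection}
We represent elements of $\Gamma$ by their coordinates in a fixed $\Q$-basis of $D^{2\times2}$. These are bounded, because $G$ is compact at infinity, and their denominators have $O(1+h_1+h_2)$ bits. By the Cartan decomposition,
\[
 h_j(\gamma)=-2\min_{k,l}v_{\fP_j}(\Nrd\gamma_{kl}).
\]
So $h_j(\gamma)$ is computable in polynomial time and is at most linear in the size of the input.

\subsection{Navigation}
The terms $2s$ in \eqref{gates} are there for the sake of the following lemma.

\begin{Lemma}\label{retraction}
If $o$ is joined to $\gamma o$ by $\ell$ steps, then it is also joined to $\gamma o$ by $\ell$ steps through points whose $j$-th coordinate is within $s$ of the segment $[o_j,\gamma o_j]$, for $j=1,2$.
\end{Lemma}
\begin{proof}
Let $(x_t,y_t)$, $0\le t\le\ell$, be the given points, and let $\bar y_t$ be the projection of $y_t$ to $[o_2,\gamma o_2]$. If $\dist(y_t,\bar y_t)\le s$, put $y_t'=y_t$. Otherwise use Lemma \ref{slack} to choose $y_t'$ within $s$ of $\bar y_t$ with $(x_t,y_t')\in\Gamma o$. Here $\bar y_t$ need not be even; we take $s$ in Lemma \ref{slack} large enough that its conclusion holds for either parity of the moving coordinate, as its proof allows. In both cases
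\[
 \dist(y_t',\bar y_t)\le\min(s,\dist(y_t,\bar y_t)).
\]
If $\bar y_t=\bar y_{t+1}$, then $\dist(y_t',y_{t+1}')\le2s$. Otherwise the geodesic from $y_t$ to $y_{t+1}$ passes through both projections, and $\dist(y_t',y_{t+1}')\le\dist(y_t,y_{t+1})$. Thus the maximum of $2s$ and the second distance does not increase, and the new points again form steps. Now repeat the argument in $T_1$, keeping the $y_t'$ fixed.
\end{proof}

\begin{Theorem}\label{navigation}
A shortest word in $S$ for a given $\gamma\in\Gamma$ can be computed in deterministic polynomial time.
\end{Theorem}
\begin{proof}
The point $\gamma'o$ lies in the region of Lemma \ref{retraction} if and only if
\[
 h_j(\gamma')+h_j(\gamma'^{-1}\gamma)\le h_j(\gamma)+2s\qquad(j=1,2).
\]
There are $O((1+h_1(\gamma))(1+h_2(\gamma)))$ such elements $\gamma'$, all of polynomial size. Run a breadth-first search from $1$ in the Cayley graph, discarding elements that violate these inequalities. By Lemma \ref{retraction} it reaches $\gamma$ along a shortest word.
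\end{proof}

\subsection{A norm equation}
In this subsection $d$ is even and $Q\subset D$ is as in Lemma \ref{algebra}. The following lemma adapts the randomized algorithms for quadratic congruences and for sums of four squares (cf. \cite{AEM,PT}). We use freely that shortest vectors in lattices of fixed rank can be found in polynomial time.

\begin{Lemma}\label{norm}
There are an integer $c_0\ge1$ and a randomized algorithm which, given an integer $m\ge1$, finds $\beta\in Q\cap\CO_D$ with $\nrd\beta=c_0^2m$ in expected polynomial time.
\end{Lemma}
\begin{proof}
It suffices to find $\beta\in Q$ of reduced norm $m$ and bounded denominator. Let $\CO$ be the ring of integers of $F'$, a field of degree $d$ over $\Q$. Write $Q=(-\xi,-\eta)_{F'}$ with $\xi,\eta\in\CO$ totally positive. Put $\CR=\CO[\sqrt{-\xi}]$ and $|u|^2=u\bar u$. Then $Q$ contains the order $\CR+\CR J$, with $\nrd(u+vJ)=|u|^2+\eta|v|^2$.

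By the Hasse--Schilling theorem every totally positive element of $F'$ is a reduced norm, so finitely many values can be treated by a table. Using the table and multiplicativity, we may assume that $m$ is large and prime to $2\xi\eta$.

\emph{Step 1: we find $\lambda\in\CR$ with $|\lambda|^2\equiv-\eta\pmod m$.} Call $r\in\CO$ useful if all its conjugates lie in $(0,m]$, its absolute norm is a prime not dividing $m$, and $r=|u|^2$ for some $u\in\CR$. By the prime ideal theorem for ray classes in $F'(\sqrt{-\xi})$, there are $\gg X/\log X$ prime ideals of degree one and norm at most $X$ that have a generator $u\in\CR$. After multiplying $u$ by a unit of $\CO$, all conjugates of $|u|^2$ are $O(X^{1/d})$. Taking for $X$ a small multiple of $m^d$, we obtain $\gg m^d/\log m$ useful elements. Each class modulo $m$ contains $O(1)$ elements with all conjugates in $(0,m]$, and these can be listed.

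For a useful $r$ a solution $u$ can be computed. Extract a square root of $-\xi$ in the prime field $\CO/r$, and let $\mathfrak a$ be the kernel of the resulting homomorphism $\CR\to\CO/r$. It contains $u$ or $\bar u$. For $0\ne v\in\mathfrak a$ the quotient $|v|^2/r$ is a totally positive algebraic integer. Its trace is therefore at least $d$, with equality only if $|v|^2=r$. So any shortest vector of $\mathfrak a$ for the form $\Tr(|v|^2/r)$ is a solution. Together with a primality test this also recognizes useful elements.

Now choose $w\in(\CR/m)^\times$ uniformly at random. This can be done by rejection, since the units have density at least $(\varphi(m)/m)^{2d}$. The algebra $\CR/m$ is \'etale over $\CO/m$, so its norm is surjective on units, and $-\eta|w|^2$ is uniform in $(\CO/m)^\times$. With probability $\gg1/\log m$ this class contains a useful $r=|u|^2$. We then take $\lambda\equiv u/w$.

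\emph{Step 2: lattice reduction.} The elements $u+vJ$ with $u\equiv\lambda v\pmod m$ form a lattice of rank $4d$ and index $m^{2d}$ in $\CR+\CR J$, on which $\nrd$ is divisible by $m$. By Minkowski's theorem its shortest vector $\beta'$ for the form $\Tr\circ\nrd$ satisfies $\Tr\nrd\beta'\ll m$. Hence $t=\nrd(\beta')/m$ is a totally positive element of $\CO$ of bounded trace, and lies in a fixed finite set. Multiply $\beta'$ by a tabulated element of reduced norm $1/t$.
\end{proof}

\subsection{Approximation}
We first approximate the rotations $\rho(\theta)=\diag(e^{i\theta}1_d,e^{-i\theta}1_d)\in U$. As in \cite{RS}, we choose a diagonal entry and complete the matrix by solving a norm equation. The use of four variables to avoid factoring appears, with ancilla qubits, in \cite{KMM}.

\begin{Proposition}\label{circle}
Given $\theta$ and $0<\varepsilon<1/2$, one can find $\gamma\in\Gamma$ with $\|\gamma-\rho(\theta)\|\ll\varepsilon$ and $|\gamma|\ll\log(1/\varepsilon)$ in expected time polynomial in $\log(1/\varepsilon)$. If $d$ is odd, the algorithm uses a factoring oracle.
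\end{Proposition}
\begin{proof}
We may assume that $\varepsilon$ is small. Choose $k$ with $p^k\asymp\varepsilon^{-4}$ and put
\[
 \mathcal M=\{z\in\Z[i]~:~|z|\le p^k,\ \re(ze^{-i\theta})\ge(1-\varepsilon^2)p^k\},\qquad m(z)=p^{2k}-|z|^2.
\]
These are the lattice points in a convex region of area $\asymp\varepsilon^3p^{2k}$ and inradius $\asymp p^{k/2}$. Suppose that $z\in\mathcal M$ and that $\beta\in\CO_D$ satisfies $\beta^\tau\beta=\beta\beta^\tau=m(z)$. Since $z$ is central in $D$, the matrix
\[
 \gamma=p^{-k}\begin{pmatrix}z&-\beta^\tau\\ \beta&\bar z\end{pmatrix}
\]
is unitary of reduced norm $1$. It lies in $\Gamma$, is within $O(\varepsilon)$ of $\rho(\theta)$, and has length $O(k)$ by Lemma \ref{length}.

If $d$ is even, choose $z\in\mathcal M$ with $|z|<p^k$ and $z\equiv p^k\pmod{c_0^2}$. Lemma \ref{norm}, applied to $m(z)/c_0^2$, supplies $\beta$.

If $d$ is odd, choose $z\in\mathcal M$ at random and factor $m(z)$. Repeat until $m(z)$ is a sum of two squares, and compute $\beta\in\Z[i]$ from the factorization. We have to bound the probability of success. Let $r_2$ count representations by two squares. The sum $\sum_{z\in\mathcal M}r_2(m(z))$ counts the integral quaternions of norm $p^{2k}$ in a cap of angular radius $\asymp\varepsilon$. The corresponding Hecke operator has degree $\asymp p^{2k}$ and norm $O(kp^k)$ on $L^2_0(\SU(2))$ (cf. \cite{LPS}). Applying it to the indicator functions of caps of half the radius gives
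\[
 \sum_{z\in\mathcal M}r_2(m(z))\ge c_1\varepsilon^3p^{2k}-O(kp^k)\gg|\mathcal M|
\]
for some $c_1>0$. Let $\sigma_0$ be the divisor function. For $m\ge1$ we have $r_2(m)^2\ll\sum\sigma_0(e)^{O(1)}$, summed over the divisors $e\le m^{1/10}$ of $m$ (cf. \cite{Lan}). The congruence $m(z)\equiv0\pmod e$ has at most $e\sigma_0(e)$ solutions modulo $e$. For $e\le p^{k/5}$ each of them accounts for $O(|\mathcal M|/e^2)$ points of $\mathcal M$. Hence
\[
 \sum_{z\in\mathcal M}r_2(m(z))^2\ll|\mathcal M|\sum_{e\le p^{k/5}}\frac{\sigma_0(e)^{O(1)}}{e}\ll k^{O(1)}|\mathcal M|.
\]
By the Cauchy--Schwarz inequality each trial succeeds with probability $\gg k^{-O(1)}$.
\end{proof}

\begin{Theorem}\label{approximation}
Given $g\in\PU(n)$ and $0<\varepsilon<1/2$, one can find a word in $S$ of length $O(\log(1/\varepsilon))$ within $\varepsilon$ of $g$, in expected time polynomial in $\log(1/\varepsilon)$. Moreover $S$ satisfies condition 4 of Definition \ref{golden}. If $d$ is odd, both algorithms use a factoring oracle.
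\end{Theorem}
\begin{proof}
Lift $g$ to $U$. Since $\Gamma$ is dense in $U$ and $\mathfrak{su}(n)$ is simple, there are $\gamma_1,\dots,\gamma_{n^2-1}\in\Gamma$ such that the vectors $\Ad(\gamma_i)\rho'(0)$ form a basis. Then
\[
 \Psi(\theta_1,\dots,\theta_{n^2-1})=\prod_i\gamma_i\rho(\theta_i)\gamma_i^{-1}
\]
is a local diffeomorphism at $0$. Finitely many $\Gamma$-translates of any neighbourhood of $1$ cover $U$. At the cost of a bounded number of gates we may thus assume that $g$ is so close to $1$ that
\[
 \theta\mapsto\theta-(d\Psi_0)^{-1}(\log\Psi(\theta)-\log g)
\]
maps a fixed ball around $0$ into itself and contracts it by a factor $1/2$. Iterating this map $O(\log(1/\varepsilon))$ times solves $\Psi(\theta)=g$ to the required precision. Apply Proposition \ref{circle} to each $\theta_i$, with $\varepsilon$ replaced by a small constant multiple of it, and apply Theorem \ref{navigation} to the resulting product. This proves the first assertion.

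Let $C$ be a large constant. The first assertion gives condition 4 when $\varepsilon\ge C^{-\ell}$. So let $\varepsilon<C^{-\ell}$, and suppose that $|\gamma|\le\ell$ and $\|\gamma-\zeta g\|\le\varepsilon$ for an $n$-th root of unity $\zeta$. In this case we recover $\gamma$ itself.

The coordinates of $\gamma$ in a fixed $F$-basis of $D^{2\times2}$ have a known common denominator $e^{O(\ell)}$ and are bounded at both real places. At the first place they are determined by $\zeta g$ up to $O(\varepsilon)$. Two numbers with these properties are equal if $C$ is large, since otherwise the norm of their difference would be a non-zero rational number of size $O(\varepsilon)$ and denominator $e^{O(\ell)}$. Each coordinate is therefore found by a lattice search in dimension two.

We do this for all $n$ values of $\zeta$ and keep the results that lie in $\Gamma$. One of them is $\gamma$. If $\gamma'$ is another, the same norm argument applied to the entries of $\Ad(\gamma)-\Ad(\gamma')$ shows that $\gamma$ and $\gamma'$ have the same image in $\PU(n)$. Theorem \ref{navigation} then gives a word of length at most $\ell$ within $\varepsilon$ of $g$.
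\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{Remark}
The set $S$ is very large, and we have not tried to estimate its size or the factor $N$. Its elements are not all of finite order, so it is not a super golden gate set in the sense of \cite{PS,EP}. The method does not apply to odd $n\ge5$, since no $p$-adic form of $\SU(n)$ then has rank one.
\end{Remark}

\end{document}
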